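\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{introremark}{Remark}[maintheorem]
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\calt}{\mathcal{T}}

\title{Dynamical uniform boundedness in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every number field, we prove unconditional uniform bounds for the number of rational preperiodic points in families $F+ce$ of endomorphisms of $\P^N$, for every $N\ge2$. The number of places of bad reduction is unrestricted. As the degree grows, the maps $F$ that we treat form a space whose dimension is asymptotic to that of the space of all regular polynomial endomorphisms. The method also covers globally coupled unicritical maps and translates of homogeneous maps of the plane along an invariant line. For reversible H\'enon maps of degree at least $5$, it bounds the lengths of the symmetric rational cycles whose length is prime to $6$.
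\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a theorem of Northcott \cite{northcott}, an endomorphism of $\P^N$ of degree $d\ge2$ over a number field $K$ has finitely many $K$-rational preperiodic points. Morton--Silverman \cite{ms} conjectured that their number is bounded in terms of $N$, $d$ and $[K:\Q]$. For Latt\`es maps this amounts to the torsion theorems of Mazur \cite{mazur} and Merel \cite{merel}. The conjecture in all dimensions would bound the torsion of abelian varieties, as Fakhruddin \cite{fakhruddin-selfmaps} showed.

Even the fixed-field form of the conjecture, in which the bound may depend on $K$, is known for very few families with unrestricted bad reduction. Zhang \cite{zhang} recently proved it for $z^d+c$ with $d\ge4$. As far as we know, the only such families treated in dimension $N\ge2$ are assembled from maps of $\P^1$, for instance as products or symmetric powers; compare the account of known results in the introduction of Ji--Xie \cite{jixie}.

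\subsection*{Uniform boundedness on projective space}

We prove the fixed-field conjecture for large classes of families in every dimension. No product structure or invariant fibration is assumed.

Let $F:\A^N\to\A^N$ be a polynomial map of degree $d$, and let $F_h$ be its homogeneous part of degree $d$. The map $F$ is \emph{regular} if $F_h^{-1}(0)=\{0\}$, in which case it extends to an endomorphism of $\P^N$. A vector $e\ne0$ is \emph{unramified} for $F$ if it is not a critical value of $F_h$. Our analogue of $z^d+c$ is the family
\[
 F_c(x):=F(x)+ce .
\]

\begin{maintheorem}\label{thm:main}
Let $K$ be a number field, let $N\ge2$, and let $d\ge\max\{5,3N-2\}$. Let $F=(F_1,\dots,F_N)$ be a regular map of degree $d$ over $K$ for which $e=(0,\dots,0,1)$ is unramified. Assume the following.
\begin{enumerate}[(a)]
\item For each $i<N$ there is a basis $y_{i,i+1},\dots,y_{i,N}$ of the linear forms in $x_{i+1},\dots,x_N$ such that
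\[
 x_i\prod_{j>i}y_{i,j}(y_{i,j}^2-x_i^2)
 \quad\text{divides}\quad F_i(0,\dots,0,x_i,\dots,x_N).
\]
\item $F_N(0,\dots,0,z)=z^d$.
\end{enumerate}
Then there is a constant $B(K,F)$ such that, for every $c\in K$, the map $F_c$ has at most $B(K,F)$ preperiodic points in $\P^N(K)$.
\end{maintheorem}

\begin{introremark}
The regular maps of degree $d$ form a space of dimension $N\binom{N+d}{N}$. For suitable bases $y_{i,j}$, the maps in Theorem~\ref{thm:main} form a dense open subset of an affine subspace of codimension $O_N(d^{N-1})$; see Proposition~\ref{prop:dimension}. Thus only a proportion $O_N(1/d)$ of the coefficients is constrained.
\end{introremark}

For the following two kinds of families, the degree need not grow with $N$.

\begin{maintheorem}\label{thm:examples}
Let $K$ be a number field, and let $F$ be a regular map of degree $d\ge5$ over $K$. The number of preperiodic points of $F_c$ in $\P^N(K)$ is bounded independently of $c\in K$ in each of the following cases.
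\begin{enumerate}[(a)]
\item $N\ge2$, $e=(1,\dots,1)$, and $F_i(x)=ax_i^d+\phi(x)$ for all $i$, where $a\in K^\times$ and $\phi$ is any polynomial of degree at most $d$ with $\phi(z,\dots,z)\in Kz^d$.
\item $N=2$, the map $F$ is homogeneous, and $e\in K^2$ is an unramified vector with $F(e)\in Ke$.
\end{enumerate}
\end{maintheorem}

\begin{introremark}
Case (a) contains Kaneko's globally coupled maps \cite{kaneko}
\[
 x_i\longmapsto(1-\varepsilon)f(x_i)+\frac{\varepsilon}{N}\sum_{j=1}^Nf(x_j),
 \qquad f(z)=z^d+c,
\]
whenever they are regular. These belong to the class of minimally critical maps studied by Ingram \cite{ingram-critical}. In case (b), the restriction to the line at infinity can be any rational map of degree $d$ having a fixed point that is not a critical value.
\end{introremark}

For periodic points the bounds are effective, and they are also uniform in the lower-order coefficients.

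\begin{maintheorem}\label{thm:uniform}
In Theorem~\ref{thm:main} or Theorem~\ref{thm:examples}(a), fix $K$, the homogeneous part $F_h$, and a finite set $S$ of places containing the archimedean ones. In the first case, fix also the bases $y_{i,j}$. There is an effectively computable bound for the number of periodic points of $F_c$ in $K^N$ that holds for all $c\in K$ and all such $F$ with $S$-integral coefficients.
\end{maintheorem}

The earlier results closest to these are the following.
\begin{itemize}
\item Pezda \cite{pezda}, Fakhruddin \cite{fakhruddin-bounded} and Hutz \cite{hutz} bound periods in every dimension in terms of a place of good reduction. Such bounds are not uniform in $c$, whose denominator may contain any finite set of primes.
\item In dimension one, Benedetto \cite{benedetto-global} bounds the number of preperiodic points of a polynomial in terms of the number of bad places. Looper \cite{looper1,looper2} obtains uniform bounds from generalizations of the $abc$ conjecture.
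\item Over complex function fields, Doyle--Poonen \cite{dp} prove uniform boundedness for $z^d+c$. Ji--Xie \cite{jixie} prove it, outside a proper subvariety, along one-parameter families on $\P^N$ with nonempty bifurcation set. Over number fields they deduce bounds for the iterated preimages of a marked point, but not for periods.
\item Zhang \cite[Theorem~1 and Corollary~1]{zhang} proves that, for $d\ge4$ and each number field $K$, the number of $K$-rational preperiodic points of $z^d+c$ is bounded independently of $c\in K$. His bound for periodic points is effective. We use this theorem on one invariant line, and his descent to Fermat curves is the model for ours.
\end{itemize}

\subsection*{H\'enon maps}

Uniform boundedness is also expected for H\'enon maps; see Ingram \cite{ingram-henon}. The map $(x,y)\mapsto(y,f(y)-x)$ is conjugate to its inverse by $(x,y)\mapsto(y,x)$, and a cycle is \emph{symmetric} if this involution preserves it. There are infinitely many symmetric cycles over $\overline K$ \cite[Proposition~7.1]{df}. Rational cycles in the quadratic case are studied in \cite{reversible}.

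\begin{maintheorem}\label{thm:henon}
Let $K$ be a number field, let $S$ be a finite set of places containing the archimedean ones, and let $d\ge5$. There is a constant $B(K,S,d)$ with the following property. Let $g\in\calo_{K,S}[z]$ be monic of degree $d$, and let $c\in K$. If
\[
 (x,y)\longmapsto\bigl(y,\ g(y)+c-x\bigr)
\]
has a symmetric cycle in $K^2$ whose length $n$ is prime to $6$, then $n\le B(K,S,d)$.
\end{maintheorem}

We do not settle the quadratic family $z^2+c$, and our constants depend on $K$ and not only on its degree. Section~\ref{sec:limits} explains where the method stops.

\subsection*{Proof strategy and organization}

Zhang starts from the fact that $P-\zeta Q$ is a unit at the good places, for distinct periodic points $P,Q$ of $z^d+c$ and $d$-th roots of unity $\zeta\ne1$. In dimension $N$, the congruence of two points is a condition of codimension $N$, so its failure produces no unit. We obtain units from divisors that a cycle cannot meet modulo a prime.

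Section~\ref{sec:local} considers an invariant hyperplane whose preimage contains three further hyperplanes of a pencil. At a good place, the three linear forms are units along every cycle outside the invariant hyperplane. At a pole of $c$, their valuations are congruent modulo $d-1$. Hence each point of the cycle lifts to one of finitely many twisted Fermat curves.

Section~\ref{sec:periodic} uses enough pencils to determine the direction of a point. Faltings's theorem then confines the cycles to boundedly many lines, and we count the points that pass from one line to another. Section~\ref{sec:preperiodic} shows that the relevant curves of preperiodic points have genus at least $2$, and proves Theorems~\ref{thm:main}--\ref{thm:uniform}.

A H\'enon map has no invariant curve. In Section~\ref{sec:henon}, the units come instead from three lines of symmetry that lie in a pencil, and a second descent proves Theorem~\ref{thm:henon}.

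\section{Kummer theory of invariant hyperplanes}\label{sec:local}

In the first two subsections, $k$ is a field with a valuation $v$ such that $v(k^\times)=\Z$. We fix an extension of $v$ to $\overline k$. The valuation of a vector is the least valuation of its coordinates. Let $F$ be a regular map of $\A^n$ of degree $d\ge5$ over $k$, and write $P_j:=F^j(P)$ for $P\in k^n$.

\begin{definition}
The map $F$ has \emph{good reduction} if its coefficients are integral and its reduction is regular of degree $d$. It has \emph{Cantor reduction} if there is $\beta\in\overline k$ with $v(\beta)<0$ such that
\[
 \widetilde F(y):=\beta^{-d}F(\beta y)
\]
has good reduction, and the reduction of $\widetilde F$ has invertible Jacobian matrix at each of its zeros.
\end{definition}

\begin{definition}
A \emph{triad} is a quadruple $(\lambda;\mu_1,\mu_2,\mu_3)$ of pairwise linearly independent linear forms with $\mu_1+\mu_2=\mu_3$. Its \emph{ratio} is $\tau:=\mu_1/\mu_3$. The map $F$ \emph{respects} the triad if
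\begin{equation}\label{eq:factor}
 \lambda\circ F=\lambda\,\mu_1\mu_2\mu_3\,R
\end{equation}
for some polynomial $R$.
\end{definition}

For the local results, we fix a triad respected by $F$ whose four forms are \emph{primitive}, that is, integral with nonzero reduction.

\subsection{Places of good reduction}

The following telescoping argument is a variant of Benedetto's product identity \cite{benedetto-product}.

\begin{lemma}\label{lem:good}
Suppose that $F$ has good reduction and that $P\in k^n$ is preperiodic. Then every $P_j$ is integral, and
\begin{equation}\label{eq:good}
 v(\lambda(P_{j+1}))\ge v(\lambda(P_j))+v\bigl((\mu_1\mu_2\mu_3)(P_j)\bigr).
\end{equation}
If $P$ is periodic and $\lambda(P)\ne0$, then every $\mu_i(P_j)$ is a unit.
\end{lemma}

\begin{proof}
If $v(x)<0$, then $v(F(x))=dv(x)$, so $x$ has infinite orbit. This proves integrality. The polynomial $R$ is integral by Gauss's lemma, so \eqref{eq:factor} gives \eqref{eq:good}. If $P$ is periodic and $\lambda(P)\neq0$, then no $\lambda(P_j)$ vanishes, because $\ker\lambda$ is invariant. Summing \eqref{eq:good} over one period gives the last assertion.
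\end{proof}

\subsection{Places of Cantor reduction}

\begin{proposition}\label{prop:cantor}
Suppose that $F$ has Cantor reduction and that $P\in k^n$ is preperiodic. Put $y_j:=P_j/\beta$.
\begin{enumerate}[(a)]
\item Every $y_j$ is integral and reduces to a zero of the reduction of $\widetilde F$.
\item For each $j$, at most one of the $\mu_i(y_j)$ is a nonunit. In particular, $v(P_j)=v(\beta)$.
\item If $\lambda(P_{j+1})\ne0$, then $d-1$ divides $v(\tau(P_j))$ and $v(1-\tau(P_j))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $t:=\beta^{1-d}$, so that $v(t)>0$ and
\begin{equation}\label{eq:scaled}
 t\,y_{j+1}=\widetilde F(y_j).
\end{equation}
If $v(y_j)<0$, then $v(y_{j+1})=dv(y_j)-v(t)<v(y_j)$, and the orbit is infinite. Hence all $y_j$ are integral, and \eqref{eq:scaled} gives (a).

Rescaling \eqref{eq:factor} gives $\lambda\circ\widetilde F=\lambda\mu_1\mu_2\mu_3\widetilde R$, where $\widetilde R$ is integral by Gauss's lemma. Thus
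\begin{equation}\label{eq:five}
 t\,\lambda(y_{j+1})=\lambda(y_j)\,\mu_1(y_j)\,\mu_2(y_j)\,\mu_3(y_j)\,\widetilde R(y_j).
\end{equation}
The reduction of $\lambda\circ\widetilde F$ has nonzero differential at the reduction of $y_j$, because $\lambda$ is primitive and the Jacobian matrix is invertible there. So two of its five factors cannot vanish at that point. Therefore exactly one factor on the right of \eqref{eq:five} is a nonunit. In particular $v(y_j)=0$, and (b) follows. Since $P_j\in k^n$, we also obtain $v(\beta)\in\Z$, and hence $v(t)\in(d-1)\Z$.

Put $a_j:=v(\lambda(y_j))\in[0,\infty]$. The nonunit factor in \eqref{eq:five} has valuation $v(t)+a_{j+1}$. If $0<a_j<\infty$, that factor is $\lambda(y_j)$, so $a_{j+1}=a_j-v(t)$. This descent must end at $0$. Hence every finite $a_j$ is an integer multiple of $v(t)$. If $a_{j+1}$ is finite, it follows that each $v(\mu_i(y_j))$ is a multiple of $v(t)$. This proves (c), because $\tau=\mu_1/\mu_3$ and $1-\tau=\mu_2/\mu_3$ are homogeneous of degree $0$.
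\end{proof}

\subsection{Twisted Fermat curves}

Let $K$ be a number field, and let $S$ be a finite set of places containing the archimedean ones. Define
\[
 T(S):=\bigl\{\tau\in K\setminus\{0,1\}\ \bigm|\ v(\tau)\equiv v(1-\tau)\equiv0\ (\mathrm{mod}\ d-1)\text{ for all }v\notin S\bigr\}.
\]
The next lemma is the descent of \cite[Section~3]{zhang}.

\begin{lemma}\label{lem:fermat}
For $d\ge5$, the set $T(S)$ is finite, and $\#T(S)$ can be bounded effectively.
\end{lemma}

\begin{proof}
Consider the classes in $K^\times/(K^\times)^{d-1}$ whose valuations outside $S$ are divisible by $d-1$. By the unit theorem and the finiteness of the class group, they have a finite, computable set $A$ of representatives. Each $\tau\in T(S)$ equals $aX^{d-1}$ for a $K$-rational point $(X,Y)$ of one of the curves
\[
 aX^{d-1}+bY^{d-1}=1,\qquad a,b\in A.
\]
These curves have genus $(d-2)(d-3)/2\ge3$. Each has finitely many rational points by Faltings \cite{faltings}. Yu--Yuan--Zhou \cite[Theorem~1.6]{yyz} bound their number explicitly in terms of the genus, the field and the places of bad reduction.
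\end{proof}

\section{Uniform boundedness of periodic points}\label{sec:periodic}

Fix a number field $K$, integers $N\ge2$ and $d\ge5$, and a nonzero vector $e\in K^N$. Let $L\subset\A^N$ be the line spanned by $e$.

\subsection{Frames}

A triad gives no information on the cycles inside $\ker\lambda$. We therefore need triads on these hyperplanes as well, and so on down to $L$.

\begin{definition}\label{def:frame}
A \emph{frame} consists of the following data over $K$:
\begin{itemize}
\item a finite set $\calv$ of linear subspaces of $\A^N$, each containing $L$, with $\A^N\in\calv$;
\item for each $V\in\calv$ other than $L$, a finite nonempty set $\calt_V$ of triads on $V$, each with $\ker\lambda\in\calv$.
\end{itemize}
Let $V^\circ\subset V$ be the locus where none of the forms in these triads vanishes. We require that two points of $V^\circ$, over any extension field of $K$, be proportional whenever all ratios from $\calt_V$ agree on them.

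A regular map $F$ of degree $d$ \emph{respects} the frame if $F(V)\subset V$ for all $V\in\calv$, each restriction $F|_V$ respects the triads in $\calt_V$, and $F(ze)=(az^d+b)e$ for some constants $a,b$.
\end{definition}

Every $\lambda$ in a frame vanishes at $e$. Hence, if $F$ respects a frame, so does every $F_c$.

\subsection{The periodic bound}

\begin{theorem}\label{thm:periodic}
Fix a frame and a finite set $S$ of places of $K$ containing the archimedean ones. There is an effectively computable constant $B$ with the following property. If a regular map $F$ of degree $d$ over $K$ respects the frame and has good or Cantor reduction at every $v\notin S$, then $F$ has at most $B$ periodic points in $K^N$.
\end{theorem}

\begin{proof}
Enlarge $S$, in terms of the frame alone, so that each $V\in\calv$ is spanned by part of a basis of $\calo_{K,S}^N$, with $e$ as the basis of $L$. We may also assume that, in these bases, all forms in $\calt_V$ are primitive at every $v\notin S$. Then $F|_V$ inherits good or Cantor reduction at $v\notin S$. Indeed, regularity passes to invariant subspaces, and an invertible Jacobian matrix remains invertible on a subspace that it preserves.

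\emph{Step 1: the case $F(0)=0$.}
The origin is then periodic, so Proposition~\ref{prop:cantor}(b) excludes Cantor reduction. Thus $F$ has good reduction at a place $v_0\notin S$ chosen in advance, and its periodic points are $v_0$-integral. Pezda \cite{pezda} gives an explicit constant $C$, depending only on $N$ and $K_{v_0}$, that bounds the length of every cycle in $\calo_{v_0}^N$ of a polynomial map with coefficients in $\calo_{v_0}$. The equation $F^j(x)=x$ has at most $d^{Nj}$ solutions. So there are at most $\sum_{j\le C}d^{Nj}$ periodic points in $K^N$.

From now on, assume that $F(0)\ne0$.

\emph{Step 2: points of $L$.}
On $L$ the map is $az^d+b$, and $a$ is an $S$-unit. It is conjugate to a map $z^d+c'$ over the fixed number field generated by the $(d-1)$-st roots of all $S$-units. Zhang's theorem \cite[Theorem~1]{zhang} effectively bounds the number of its periodic points.

\emph{Step 3: points outside $L$.}
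Let $P\in K^N\setminus L$ be periodic, and let $V$ be a minimal member of $\calv$ containing $P$. Consider a triad in $\calt_V$. No $P_j$ lies in $\ker\lambda$, since this subspace is invariant and does not contain $P$. By \eqref{eq:factor}, no $\mu_i(P_j)$ vanishes either. Hence the whole cycle lies in $V^\circ$.

Lemma~\ref{lem:good} and Proposition~\ref{prop:cantor}(c) give $\tau(P_j)\in T(S)$ for every $j$ and every ratio $\tau$ from $\calt_V$. By the definition of a frame, the $K$-rational cycles contained in $V^\circ$ therefore lie in a union of at most
\[
 M_V:=(\#T(S))^{\#\calt_V}
\]
lines $K\xi$ with $\xi\in V^\circ(K)$.

Let $K\xi$ and $K\xi'$ be two of these lines, possibly equal. The condition $F(u\xi)\in K\xi'$ is a system of polynomial equations of degree at most $d$ in $u$. It fails at $u=0$, because $F(0)$ is a nonzero vector in $\ker\lambda$ while $\lambda(\xi')\ne0$. So it has at most $d$ solutions. Thus the $K$-rational cycles contained in $V^\circ$ have at most $dM_V^2$ points in total. Sum over $V$ and apply Lemma~\ref{lem:fermat}.
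\end{proof}

\section{Uniform boundedness of preperiodic points}\label{sec:preperiodic}

We keep the notation of Section~\ref{sec:periodic}. Theorems~\ref{thm:main} and~\ref{thm:examples} are special cases of the following result.

\begin{theorem}\label{thm:general}
Let $F$ be a regular map of degree $d\ge5$ over $K$ that respects a frame, and suppose that $e$ is unramified for $F$. Then the number of preperiodic points of $F_c$ in $\P^N(K)$ is bounded independently of $c\in K$. Moreover, for all but finitely many $c\in K$, every periodic point of $F_c$ in $K^N$ lies on $L$.
\end{theorem}

We first determine the reduction of $F_c$. By homogeneity, $-e$ is also unramified, so $F_h+e$ has $d^N$ zeros, all simple. Let $v$ be a place at which $F$ has good reduction, $e$ is integral, and the reduction of $F_h+e$ has only simple zeros. If $v(c)\ge0$, then $F_c$ has good reduction. If $v(c)<0$ and $\beta^d=c$, then
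\begin{equation}\label{eq:family}
 \beta^{-d}F_c(\beta y)\equiv F_h(y)+e\pmod{\beta^{-1}},
\end{equation}
so $F_c$ has Cantor reduction.

Like Doyle--Poonen \cite{dp}, we pass from periodic to preperiodic points by showing that certain parameter curves have genus at least $2$. We do this with the $abc$ inequality for function fields, whose use in this setting goes back to Looper \cite{looper1}.

\subsection{Curves of genus at most one}

\begin{proposition}\label{prop:genus}
Let $F$ be as in Theorem~\ref{thm:general}. There is an integer $\ell$ with the following property. Let $k$ be the function field of a smooth projective curve of genus at most $1$ over $\overline K$, and let $c\in k$ be nonconstant. Then $F_c^\ell(P)\in L$ for every preperiodic point $P\in k^N$ of $F_c$.
\end{proposition}

\begin{proof}
Put $M:=2+8d^N\max_V\#\calt_V$ and $P_j:=F_c^j(P)$. We show that if $P\in V$ for some $V\in\calv$ other than $L$, then $P_M\in\ker\lambda$ for some triad in $\calt_V$. The proposition follows with $\ell=(N-1)M$.

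Suppose otherwise. Then \eqref{eq:factor} shows that $P_j\in V^\circ$ for $j<M$. The map $F_c|_V$ has Cantor reduction at the poles of $c$ and good reduction elsewhere. For each pole $v$, put $s_v:=-v(c)/d$, and let $H:=\sum_vs_v>0$. By Lemma~\ref{lem:good} and Proposition~\ref{prop:cantor}(b),
\begin{equation}\label{eq:poles}
 v(P_j)=-s_v\ \text{ at the poles of }c,\qquad v(P_j)\ge0\ \text{ elsewhere}.
\end{equation}

\emph{Step 1: few ratios are nonconstant.}
Fix a triad in $\calt_V$. For $j<M$, let $\gamma_j$ be the number of zeros of $(\mu_1\mu_2\mu_3)(P_j)$ away from the poles of $c$, counted with multiplicity. By \eqref{eq:poles}, the nonzero function $\lambda(P_M)$ has at most $H$ zeros. Summing \eqref{eq:good} over $j<M$ and over the good places gives
\begin{equation}\label{eq:sum}
 \sum_{j<M}\gamma_j\le H.
\end{equation}

Suppose that $\tau(P_j)$ is nonconstant, of degree $h$. Since the genus is at most $1$, Riemann--Hurwitz shows that it takes a value in $\{0,1,\infty\}$ at no fewer than $h$ distinct points. At most $\gamma_j$ of these points are not poles of $c$. At the others, the multiplicity is at least $d-1\ge4$ by Proposition~\ref{prop:cantor}(c), so there are at most $3h/4$ of them. Hence
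\[
 h\le4\gamma_j.
\]

We next bound $h$ from below. Let $v$ be a pole of $c$, put $y:=P_j/\beta$ with $\beta^d=c$, and let $\rho$ be the reduction of $y$. It is a simple zero of $F_h+e$. Therefore \eqref{eq:scaled} and \eqref{eq:family} give
\[
 v(y-\rho)=v(F_h(y)+e)\ge s_v.
\]
By Proposition~\ref{prop:cantor}(b), the rational map $\tau:V\dashrightarrow\P^1$ is defined at $\rho$. So $\tau(P_j)=\tau(y)$ takes the value $\tau(\rho)$ at $v$ with multiplicity at least $s_v$. There are at most $d^N$ possibilities for $\rho$, whence $H\le d^Nh$.

Thus $\gamma_j\ge H/(4d^N)$. By \eqref{eq:sum}, the function $\tau(P_j)$ is nonconstant for at most $4d^N$ indices $j<M$.

\emph{Step 2: two consecutive constant directions.}
By Step~1 and the choice of $M$, there is $j$ with $j+1<M$ such that all ratios from $\calt_V$ are constant at both $P_j$ and $P_{j+1}$. Let $\xi,\xi'\in V^\circ(\overline K)$ be the values of $P_j,P_{j+1}$ at a general point of the curve. The definition of a frame gives
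\[
 P_j=u\xi,\qquad P_{j+1}=u'\xi'
\]
with $u,u'\in k^\times$. By \eqref{eq:poles}, both $u$ and $u'$ have degree $H$. On the other hand, $\lambda(e)=0$, so \eqref{eq:factor} for $F|_V$ gives
\[
 \lambda(\xi')\,u'=(\lambda\mu_1\mu_2\mu_3)(\xi)\,u^4R(u\xi).
\]
The right side is a nonzero polynomial in $u$ with constant coefficients and of degree at least $4$. Hence $\deg u'\ge4H$, a contradiction.
\end{proof}

\subsection{Passage to number fields}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The restriction of $F_c$ to the hyperplane at infinity does not depend on $c$. By Northcott's theorem, it is therefore enough to count points in $K^N$, and we may discard finitely many parameters $c$.

By \eqref{eq:family}, there is a finite set $S$ outside which every $F_c$ has good or Cantor reduction. So Theorem~\ref{thm:periodic} bounds the periods of the periodic points in $K^N$. On $L$, the family is $az^d+b+c$, which is conjugate to a monic unicritical family over $K(a^{1/(d-1)})$. By \cite[Corollary~1]{zhang}, it has at most $B_0$ preperiodic points in $L(K)$, with $B_0$ independent of $c$. Hence there are integers $r\ge0$ and $n\ge1$, independent of $c$, such that
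\[
 F_c^{r+n}(Q)=F_c^r(Q)
\]
whenever $Q\in K^N$ is periodic, or is preperiodic and lies on $L$.

Take $\ell$ from Proposition~\ref{prop:genus}, and define
\[
 Y:=\bigl\{(c,P)\in\A^1\times\A^N\ \bigm|\ F_c^{\ell+1+r+n}(P)=F_c^{\ell+1+r}(P),\ \ F_c^\ell(P)\notin L\bigr\}.
\]
Since $F_c$ is regular, the projection of $Y$ to the $c$-line has finite fibers. So each geometric component of $Y$ is a point or a curve on which $c$ is nonconstant. Proposition~\ref{prop:genus}, applied to the generic point, shows that each such curve has geometric genus at least $2$. By Faltings's theorem, $Y(K)$ is finite.

Let $c\in K$ lie outside the image of $Y(K)$. A periodic point $P\in K^N$ satisfies the equation of $Y$, so $F_c^\ell(P)\in L$, and hence $P\in L$. Thus every preperiodic point in $K^N$ eventually enters $L$. If one of them needed more than $\ell$ steps to do so, some point of its orbit would need exactly $\ell+1$ steps, and would give a point of $Y(K)$ above $c$. So $F_c^\ell$ maps all preperiodic points in $K^N$ into $L$, and there are at most $d^{N\ell}B_0$ of them.
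\end{proof}

\subsection{The three families}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:examples} and~\ref{thm:uniform}]
We may replace $K$ by a finite extension. In each case we construct a frame respected by $F$.

In Theorem~\ref{thm:main}, let $\calv$ consist of the spaces $V_i=\{x_1=\dots=x_{i-1}=0\}$ for $1\le i\le N$. They are invariant by (a). For $i<N$, let $\calt_{V_i}$ consist of the triads
\[
 (x_i;\ y_{i,j}+x_i,\ y_{i,j}-x_i,\ 2y_{i,j}),\qquad j>i.
\]
Their ratios determine all the quotients $y_{i,j}/x_i$. Hence they determine a point of $V_i^\circ$ up to a scalar.

In Theorem~\ref{thm:examples}(a), let $\calv$ consist of $\A^N$ and all intersections of hyperplanes $x_i=x_j$. Fix three distinct $d$-th roots of unity $\zeta_1,\zeta_2,\zeta_3\ne1$. For each pair $i,j$ such that $x_i-x_j$ is nonzero on $V$, take a triad with $\lambda=x_i-x_j$ and with $\mu_l$ a suitable multiple of $x_i-\zeta_lx_j$. It is respected because $F_i-F_j=a(x_i^d-x_j^d)$. Its ratio determines $[x_i:x_j]$, so these triads form a frame.

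We must also check that $e$ is unramified in this case. For each of the $d^{N-1}$ vectors $\zeta$ whose coordinates are $d$-th roots of unity, the last being $1$, the vector $F_h(\zeta)$ is a multiple of $e$. It is nonzero by regularity. So the line through $\zeta$ contains $d$ solutions of $F_h(x)=e$. This gives $d^N$ distinct solutions, and by B\'ezout's theorem they are all simple.

In Theorem~\ref{thm:examples}(b), let $\calv=\{\A^2,L\}$, and let $\lambda$ define $L$. Each line on which $\lambda\circ F$ vanishes contains a preimage of $e$, and $F$ is \'etale there. So the binary form $\lambda\circ F$ has $d$ distinct linear factors, one of which is $\lambda$. Any three of the others can be scaled to complete a triad, whose ratio is a coordinate on $\P^1$.

Theorem~\ref{thm:general} now gives Theorems~\ref{thm:main} and~\ref{thm:examples}. In Theorem~\ref{thm:uniform} the frame is fixed. After an enlargement of $S$ depending only on $F_h$ and $e$, the congruence \eqref{eq:family} shows that all the maps $F_c$ have good or Cantor reduction outside $S$. Apply Theorem~\ref{thm:periodic}.
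\end{proof}

\begin{proposition}\label{prop:dimension}
Let $N\ge2$ and $d\ge\max\{5,3N-2\}$. There are bases $y_{i,j}$ over $\Q$ for which the maps satisfying the hypotheses of Theorem~\ref{thm:main} form a dense open subset of an affine space. Its codimension among all polynomial maps of degree at most $d$ is
\[
 d+1+\sum_{n=2}^N\left(\binom{d+n}{n}-\binom{d-2n+2}{n}\right)=O_N(d^{N-1}).
\]
\end{proposition}

\begin{proof}
For $n=N-i+1$, condition (a) asks that a polynomial in $n$ variables be divisible by a given form of degree $3n-2$. Condition (b) prescribes $d+1$ coefficients. This gives the codimension. The remaining hypotheses are open, so it suffices to construct one homogeneous example.

We use induction on $N$, starting from $z^d$. Let $F'=(F_2',\dots,F_N')$ be an example in the variables $x_2,\dots,x_N$. Choose the basis $y_{1,j}$ and a form $R$ of degree $d-3N+2$ in general position. Then
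\[
 F_1:=x_1R\prod_{j>1}y_{1,j}(y_{1,j}^2-x_1^2)
\]
is squarefree, and $F_1/x_1$ is nonzero at the finitely many points $(0,\rho)$ with $F'(\rho)=(0,\dots,0,1)$. For $i\ge2$, put $F_i:=F_i'+x_1Q_i$, where $Q_i$ is a general form of degree $d-1$.

Let $Z\subset\P^{N-1}$ be the scheme $F_1=\dots=F_{N-1}=0$. Its points on $x_1=0$ are the points $[0:\rho]$. There $F_N\ne0$, and $Z$ is reduced because the Jacobian matrix of $F$ is block triangular and invertible. On $x_1\ne0$, the forms $F_2,\dots,F_N$ move without base points. By Bertini's theorem, $Z$ is finite and reduced there too, and it avoids $F_N=0$. Hence $F$ is regular and $F^{-1}(e)$ has $d^N$ distinct points.
\end{proof}

\section{Symmetric cycles of H\'enon maps}\label{sec:henon}

We use the notation of Theorem~\ref{thm:henon}, put $f:=g+c$, and enlarge $S$ to contain the places above $d$. A cycle of length $n$ is given by a sequence $(x_k)_{k\in\Z}$ in $K$, of exact period $n$, such that
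\begin{equation}\label{eq:henon}
 x_{k+1}+x_{k-1}=f(x_k).
\end{equation}
Call a place $v\notin S$ \emph{good} if $v(c)\ge0$ and \emph{bad} otherwise.

\subsection{Differences along a cycle}

For $b\in\Z$, the sequence $\delta_k=\delta_k^{(b)}:=x_{k+b}-x_k$ satisfies
\begin{equation}\label{eq:difference}
 \delta_{k+1}+\delta_{k-1}=G_k\delta_k,
\end{equation}
where $G_k$ is the value of the polynomial $(g(X)-g(Y))/(X-Y)$ at $(x_{k+b},x_k)$. In particular, if $n\nmid b$, then no two consecutive terms $\delta_k$ vanish.

Part (a) of the next lemma adapts the dynamical units of Narkiewicz \cite{narkiewicz} and Morton--Silverman \cite{ms-units}.

\begin{lemma}\label{lem:henon-local}
Let $v\notin S$.
\begin{enumerate}[(a)]
\item If $v$ is good, then $\gamma_v(b):=\min\{v(\delta_k),v(\delta_{k+1})\}$ is independent of $k$, and it depends on $b$ only through $\gcd(b,n)$.
\item If $v$ is bad, then $s_v:=-v(c)/d$ is an integer, and $v(x_k)=-s_v$ for all $k$. If $v(\delta_k)>-s_v$, then $v(G_k)=-(d-1)s_v$.
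\item If $v$ is bad, $\delta_k\ne0$ and $v(\delta_{k-1})\ge v(\delta_k)$, then
\[
 v(\delta_k)\equiv-s_v\pmod{d-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Applying \eqref{eq:henon} at an index where $v(x_k)$ is least shows that all $x_k$ are integral. So all $G_k$ are integral, and \eqref{eq:difference} shows that the minimum does not depend on $k$. Thus $\gamma_v(b)=\min_kv(x_{k+b}-x_k)$. For each $r$, the set $\{b:\gamma_v(b)\ge r\}$ is therefore a subgroup of $\Z$ containing $n$. This gives the last assertion.

(b) Applying \eqref{eq:henon} at an index where $v(x_k)$ is least shows that $v(x_k)\ge-s_v$ for all $k$. If some $v(x_k)>-s_v$, then $v(f(x_k))=-ds_v$, which contradicts \eqref{eq:henon}. Hence $v(x_k)=-s_v$ for all $k$. If $v(\delta_k)>-s_v$, then $G_k/x_k^{d-1}$ reduces to the unit $d$.

(c) We have $v(\delta_k)\ge-s_v$. If the inequality is strict, then (b) and \eqref{eq:difference} give
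\[
 v(\delta_{k+1})=v(\delta_k)-(d-1)s_v,
\]
and the hypothesis of (c) holds at $k+1$. This descent ends at $-s_v$.
\end{proof}

Say that $z\in K^\times$ has \emph{type $b$} outside a finite set $S'\supset S$ if, for every $v\notin S'$,
\[
 v(z)=\gamma_v(b)\ \text{ when $v$ is good},\qquad
 v(z)\equiv-s_v\ (\mathrm{mod}\ d-1)\ \text{ when $v$ is bad}.
\]
Lemma~\ref{lem:henon-local} has two immediate consequences.
\begin{enumerate}[(i)]
\item If $n\nmid b$ and $\delta^{(b)}_{k-1}\in\{0,-\delta^{(b)}_k\}$, then $\delta_k^{(b)}$ has type $b$ outside $S$.
\item If $z_1+z_2=z_3$, each $z_i$ has type $b_i$ outside $S'$, and the three numbers $\gcd(b_i,n)$ are equal, then $z_1/z_3\in T(S')$.
\end{enumerate}

\subsection{Two descents}

\begin{proof}[Proof of Theorem~\ref{thm:henon}]
Assume that $n>1$. Symmetry means that there is an integer $w$ with $x_{w-k}=x_k$ for all $k$. Since $n$ is odd, we may shift the indices so that $x_{-k}=x_k$.

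\emph{Step 1: many points of the cycle lie on boundedly many curves.}
Put
\[
 D_{2j+1}:=x_{j+1}-x_j,\qquad D_{2j}:=x_{j+1}-x_{j-1}.
\]
By symmetry,
\[
 \delta^{(2j+1)}_{-j}=D_{2j+1}=-\delta^{(2j+1)}_{-j-1},
 \qquad \delta^{(2j)}_{-j+1}=D_{2j},\qquad \delta^{(2j)}_{-j}=0.
\]
So (i) shows that $D_b$ has type $b$ outside $S$ whenever $n\nmid b$.

Call $j\in\Z/n\Z$ \emph{admissible} if $(2j-1)j(2j+1)$ is prime to $n$. Since $D_{2j-1}+D_{2j+1}=D_{2j}$, property (ii) gives $\tau_j:=D_{2j-1}/D_{2j}\in T(S)$ for admissible $j$. The definition of $\tau_j$ can be written as
\begin{equation}\label{eq:curve}
 x_j=(1-\tau_j)x_{j-1}+\tau_jx_{j+1}.
\end{equation}

If $\tau_j\ne1/2$, give $j$ the color $\tau_j$ and put $z_j:=x_j$. If $\tau_j=1/2$, give $j$ the color $(1/2,x_j)$ and put $z_j:=x_{j+1}$. In the second case $f(x_j)=2x_j$. Hence there are at most $C:=\#T(S)+d$ colors.

\emph{Step 2: descent within one color.}
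Choose a finite set $S'\supset S$ such that $1-\tau$ and $2\tau-1$ are $S'$-units for all $\tau\in T(S)\setminus\{1/2\}$. By Lemma~\ref{lem:fermat}, we can do this in terms of $K$, $S$ and $d$ alone. We claim that, for distinct admissible $i,j$ of the same color, $z_i-z_j$ is nonzero and has type $i-j$ outside $S'$.

Write $\delta=\delta^{(i-j)}$. If $\tau_j=1/2$, then $\delta_j=0$ and $z_i-z_j=\delta_{j+1}$, so (i) applies. Otherwise $z_i-z_j=\delta_j$. Subtracting \eqref{eq:curve} for $j$ from \eqref{eq:curve} for $i$, and using \eqref{eq:difference}, gives
\[
 (2\tau_j-1)\,\delta_{j+1}=\bigl(1-(1-\tau_j)G_j\bigr)\,\delta_j.
\]
Thus $\delta_j\ne0$. Let $v\notin S'$. If $v$ is good, then $v(\delta_{j+1})\ge v(\delta_j)$, so $v(\delta_j)=\gamma_v(i-j)$. If $v$ is bad, then either $v(\delta_j)=-s_v$, or Lemma~\ref{lem:henon-local}(b) gives
\[
 v(\delta_{j+1})=v(\delta_j)-(d-1)s_v.
\]
In the latter case, Lemma~\ref{lem:henon-local}(c) applies at $k=j+1$. This proves the claim.

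Put $M:=\max\{1,\#T(S')\}$, and fix distinct admissible $i,j$ of the same color. Consider the admissible $l$ of that color such that
\begin{equation}\label{eq:gcd}
 \gcd(l-i,n)=\gcd(l-j,n)=\gcd(i-j,n).
\end{equation}
By the claim and (ii), the quotients $(z_l-z_i)/(z_j-z_i)$ are distinct elements of $T(S')$. So there are at most $M$ such $l$.

\emph{Step 3: counting.}
Let $p$ be a prime factor of $n$, and let $p^a$ be the exact power of $p$ dividing $n$. Identify the residues $j\equiv1\pmod{n/p^a}$ with $\Z/p^a\Z$. Since $n$ is prime to $6$, exactly $p^{a-1}(p-3)$ of them are admissible.

We show by induction on $r$ that each color occurs at most $3M\cdot2^r$ times in a class modulo $p^{a-r}$. This is clear for $r=0$. For $r\ge1$, divide the class into its $p$ subclasses modulo $p^{a-r+1}$. If the color occurs in at most two of them, the induction hypothesis applies. Otherwise choose three indices of that color in distinct subclasses. Every index $l$ of the class lies outside the subclasses of two of these indices, and satisfies \eqref{eq:gcd} with that pair. By Step~2, the color then occurs at most $3M$ times.

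Taking $r=a$ gives $p^{a-1}(p-3)\le3CM\cdot2^a$. Since $p\ge5$,
\[
 \tfrac25\,p^{a/2}\le\tfrac25\,(p/2)^a\le3CM.
\]
Thus every prime power dividing $n$ is bounded in terms of $K$, $S$ and $d$, and so is $n$.
\end{proof}

\section{Effectivity and limits of the method}\label{sec:limits}

\subsection{Effectivity}

Theorems~\ref{thm:uniform} and~\ref{thm:periodic} use only the cardinality of $T(S)$, which is why they are effective. Our proofs of the other main theorems are not. Theorem~\ref{thm:general} uses the parameters $c$ that occur in $Y(K)$, and Theorem~\ref{thm:henon} uses the elements of $T(S)$ to choose $S'$. Faltings's theorem does not bound the heights of either.

\subsection{Remaining obstructions}

The Fermat exponent is $d-1$, so the argument says nothing about quadratic or cubic maps. As in \cite{zhang}, the number of twists involves the class group of $K$, so the argument does not give bounds in terms of $[K:\Q]$ alone.

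The triads, and the symmetry and coprimality hypotheses in Theorem~\ref{thm:henon}, are what make the relevant ratios units at the good places. Without them, the Fermat curves acquire coefficients that vary with $c$. The following is a natural first case to consider without invariant hyperplanes.

\begin{question}
Let $A\in\mathrm{GL}_2(K)$, let $e\in K^2$ be arbitrary, and let $d\ge5$. Is the number of $K$-rational periodic points of $(x_1,x_2)\mapsto A(x_1^d,x_2^d)+ce$ bounded independently of $c\in K$?
\end{question}

Theorem~\ref{thm:examples}(b) gives a positive answer when $e$ is unramified and spans an invariant line.

\end{document}
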